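\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\1}{\mathds 1}
\newcommand{\ii}{\infty}
\newcommand{\bx}{\mathbf x}
\newcommand{\be}{\mathbf e}
\newcommand{\gA}{\mathfrak A}
\newcommand{\gM}{\mathfrak M}
\newcommand{\gH}{\mathfrak H}
\newcommand{\gS}{\mathfrak S}
\newcommand{\gb}{\mathfrak b}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\dG}{{\rm d}\Gamma}
\DeclareMathOperator{\tr}{Tr}
\newcommand{\pscal}[1]{\langle #1\rangle}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

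\title[Return to equilibrium for infinitely many particles]{Return to equilibrium for infinitely many interacting quantum particles in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove return to equilibrium for the Schr\"odinger dynamics of an infinite gas of bosons or fermions with Hamiltonian
$$H=\sum_i-\Delta_{\bx_i}+\sum_{i<j}w(\bx_i-\bx_j),$$
on the line or in an infinite tube. The potential $w$ is smooth, has finite range and is superstable, the last condition being unnecessary for fermions on the line. Its strength, the chemical potential and the positive temperature are arbitrary. Every state of finite entropy relative to the Gibbs state converges to it on local observables, and the Liouvillian has purely absolutely continuous spectrum apart from the simple eigenvalue $0$. For fermions on the line we also treat extensive perturbations: when a periodic external potential of any size is switched off, the gas becomes homogeneous faster than any inverse power of time. The proofs combine Galilean invariance with light cones that grow more slowly than $t^2$.
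\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Hartree equation
\begin{equation}\label{eq:Hartree}
i\partial_t\gamma=[-\Delta+w*\rho_\gamma,\gamma]
\end{equation}
is a mean-field model for a quantum gas with pair potential $w$, in which $\gamma$ is the one-particle density matrix and $\rho_\gamma$ is its density. Lewin and Sabin~\cite{LS1} showed that it makes sense for infinitely many particles. At positive temperature, for $d\le3$ and a defocusing $w$, they solved~\eqref{eq:Hartree} globally for all data of finite entropy relative to the thermal state $\gamma_f=f(-\Delta)$. They then asked what becomes of the solution at large times. Convergence to $\gamma_f$ has since been obtained for small perturbations in dimensions $d\geq2$, see for instance~\cite{LS2,CHP,CdS,Had,BHS}.

This question is the mean-field form of an older one. Consider the infinite gas governed by the many-body Hamiltonian
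\begin{equation}\label{eq:H}
\boxed{H=\sum_i-\Delta_{\bx_i}+\sum_{i<j}w(\bx_i-\bx_j),}
\end{equation}
with Gibbs state $\omega$ and Heisenberg evolution $\tau_t$. The gas is said to \emph{return to equilibrium}~\cite{Rob,BR} if $\phi(\tau_t(A))\to\omega(A)$ for every local perturbation $\phi$ of $\omega$ and every observable $A$. This property is known for free gases, for the XY chain~\cite{Ara84}, for a Fermi gas with a weak interaction localized in space~\cite{BM}, and for small systems weakly coupled to a free reservoir~\cite{JP,BFS}. Its classical analogue holds for hard rods~\cite{Sin,AGL}. In these examples the dynamics is free at infinity, possibly after an exact transformation. We know of no earlier proof for a quantum gas whose particles interact everywhere through a general pair potential.

In this paper we prove return to equilibrium for~\eqref{eq:H} when the gas is unbounded in one direction. There is no mean-field approximation, no ultraviolet cutoff and no small parameter. The admissible initial states include all those of finite relative entropy, which is the many-body version of the class used in~\cite{LS1}. For fermions on the line we also prove a relaxation result for states which are far from equilibrium everywhere.

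Let us describe the mechanism informally. Up to time $t$, an observable near the origin only feels the particles in an interval of some length $\ell$. The mean velocity of these particles has thermal fluctuations of size $\ell^{-1/2}$. Now the boosts $\gb_u$ and the translations $\sigma_x$ satisfy
\begin{equation}\label{eq:Galilei}
\boxed{\gb_u\,\tau_t\,\gb_{-u}=\tau_t\,\sigma_{2ut}}
\end{equation}
for every $w$. The fluctuations therefore shift the whole picture by a random distance of order $t\ell^{-1/2}$. If $\ell\ll t^2$, this erases every structure of fixed wavelength, whatever the collisions do. With $n$ unbounded directions the shift would be $t\ell^{-n/2}$, and for this reason our results do not cover $\R^2$ or $\R^3$.

Several ideas used here come from earlier work. Narnhofer and Thirring~\cite{NT} derived mixing properties from Galilean invariance for fermions with a momentum cutoff in the interaction. The obstacle in our setting is that a Gibbs state is disjoint from its boosts. We boost only a finite part of the gas, in the spirit of Mermin--Wagner arguments~\cite{Mer}, and we control the cost by the Combes--Thomas method~\cite{CT}. Fluctuations of conserved quantities inside a light cone were used to bound diffusion constants from below in~\cite{Pro,MDY,Doy}. For lattice systems, ergodicity along almost every ray in space-time was proved in~\cite{AD}.

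We also have to construct the infinite dynamics, which is a delicate matter in the continuum (see~\cite[Sec.~6.3]{BR} and~\cite{Sie}). At equilibrium we truncate the local energy, as was done for lattice bosons in~\cite{KVS,DLL}. Out of equilibrium we compare with a smeared interaction similar to that of~\cite{GNRS}. A Lieb--Robinson bound without cutoff for fermions on the line was recently obtained by Lemm, Lu and Singh~\cite{LLS}. Since the condition $\ell\ll t^2$ is essential for us, we prove the light cones in the form that we need.

The results are stated in Section~\ref{sec:results}. Section~\ref{sec:bounds} contains local bounds on Gibbs states, from which we construct the infinite gas in Sections~\ref{sec:limit} and~\ref{sec:cone}. Return to equilibrium is proved in Section~\ref{sec:boost}, and extensive perturbations are treated in Section~\ref{sec:quench}.

\section{Main results for interacting Bose and Fermi gases}\label{sec:results}

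\subsection{The infinite gas}

We consider spinless bosons or fermions in $X=\R\times\T$, where $\T$ is a flat torus of dimension $d-1\geq0$ and of any size. We write $\bx=(x,y)$ and $p=-i\nabla$, and we call $\be$ the unit vector of the axis $\R$. The potential $w\in C^\ii_c(X)$ is real and even. We choose the unit of length so that $w(x,y)=0$ for $|x|\geq1$, and we assume \emph{one} of the following conditions.

\smallskip

\noindent$\bullet$ (A1) \emph{Superstability}~\cite{Rue}: there is $c_0>0$ such that, for every finite positive measure $m$ on $X$,
\begin{equation}\label{eq:superstable}
\iint w(\bx-\bx')\,dm(\bx)\,dm(\bx')\geq c_0\sum_{z\in\Z}m\big([z,z+1)\times\T\big)^2.
\end{equation}

\noindent$\bullet$ (A2) \emph{Fermions on the line}: $d=1$ and the particles are fermions.

\smallskip

\noindent Condition (A1) holds if $w\geq0$ and $w(0)>0$. It also holds in the defocusing case $\widehat w\geq0$ of~\cite{LS1}, provided that $\widehat w(0)>0$.

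For a bounded interval $I$, let $\cF_I$ be the Fock space over $L^2(I\times\T)$ and let $\cN_I$ be its number operator. The \emph{observables} in $I$ form the algebra $\gA_I$ of bounded operators on $\cF_I$ which commute with $\cN_I$. These algebras increase with $I$, those of disjoint intervals commute, and we set $\gA=\bigcup_I\gA_I$. A \emph{state} $\phi$ is a consistent family of density matrices $\phi_I\in\gA_I$, seen as a functional on $\gA$. The \emph{relative entropy} of two states is
$$\cH(\phi,\omega):=\sup_I\ \tr\phi_I(\log\phi_I-\log\omega_I).$$
The translation by $x\be$ acts on $\gA$ and is denoted by $\sigma_x$. The boosts are
$$\gb_u(A):=e^{iu\sum_ix_i}\,A\,e^{-iu\sum_ix_i},\qquad u\in\R.$$
We call $A\in\gA_I$ \emph{analytic} if $u\mapsto\gb_u(A)$ extends to an entire function with values in $\gA_I$. Its norm then depends only on ${\rm Im}\,u$. The observable $A\1(\cN_I\le n)$ is analytic for every $A\in\gA_I$. So are bounded functions of the positions and, for fermions, the monomials $a^*(f_1)\cdots a^*(f_n)a(g_n)\cdots a(g_1)$ with compactly supported $f_j,g_j$.

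Fix $\beta>0$ and $\mu\in\R$. For $R\geq10$, let $H_R$ be the operator~\eqref{eq:H} on the Fock space over $L^2(X_R)$, where $X_R=(\R/R\Z)\times\T$. We set
$$K=H_R-\mu\cN,\qquad \Gamma=\frac{e^{-\beta K}}{\tr e^{-\beta K}},\qquad \omega_R(A)=\tr(\Gamma A),$$
and $\tau^R_t(A)=e^{itH_R}Ae^{-itH_R}$. The next statement defines the infinite system.

\begin{proposition}[Thermodynamic limit]\label{prop:limit}
(i) There is a translation-invariant state $\omega$ such that $\omega_R\to\omega$ in norm on each $\gA_I$. In its GNS representation $(\gH,\pi,\Omega)$, define $\cP$ by $e^{-ix\cP}\pi(A)\Omega=\pi(\sigma_xA)\Omega$. Then $\ker\cP=\mathbb C\Omega$.

(ii) The vector $\Omega$ is separating for $\gM=\pi(\gA)''$. There is a self-adjoint operator $\cL$ on $\gH$, which commutes with $\cP$ and satisfies $\cL\Omega=0$, such that $\tau_t=e^{it\cL}\,\cdot\,e^{-it\cL}$ preserves $\gM$ and, for $A,B,B'\in\gA$,
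\begin{equation}\label{eq:Green}
\lim_{R\to\ii}\omega_R\big(B^*\tau^R_t(A)B'\big)=\pscal{\pi(B)\Omega,\tau_t(\pi(A))\pi(B')\Omega}.
\end{equation}
\end{proposition}

From now on we omit $\pi$. The operator $\cL$ is the \emph{Liouvillian}, and a state is \emph{normal} if it is given by a density matrix on $\gH$.

\subsection{Local perturbations}

Our main result is the following.

\begin{theorem}[Return to equilibrium]\label{thm:return}
Assume (A1) or (A2), and let $\beta>0$ and $\mu\in\R$. Then the spectrum of $\cL$ on $\{\Omega\}^\perp$ is purely absolutely continuous. Every state with $\cH(\phi,\omega)<\ii$ is normal, and every normal state $\phi$ satisfies
$$\boxed{\lim_{t\to\pm\ii}\phi\big(\tau_t(A)\big)=\omega(A)\qquad\text{for all }A\in\gM.}$$
\end{theorem}

We deduce this from an estimate on the symmetrized correlations, in which the two observables are separated by the imaginary time $\beta/2$. It says that a mode of wave number $k$ is damped within a time $k^{-2}$, up to an arbitrarily small loss in the exponent.

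\begin{theorem}[Decay at non-zero wave number]\label{thm:decay}
Under the same assumptions, let $A,B\in\gA$ be analytic, and let $g\in C^\ii_c(\R\setminus\{0\})$, $0<\epsilon<1/2$ and $M>0$. Then
\begin{equation}\label{eq:decay}
\left|\pscal{B\Omega,e^{-\beta\cL/2}e^{it\cL}g(\cP/k)A\Omega}\right|\le C|t|^{-M}
\end{equation}
for all $|t|\geq1$ and $k\geq|t|^{-1/2+\epsilon}$, with $C$ independent of $t$ and $k$.
\end{theorem}

\begin{remark}
The mechanism is absent from Hartree theory, where the mean velocity does not fluctuate. The contact interaction $w=\lambda\delta$ on the line gives an explicit illustration. Let $f$ be the Fermi--Dirac function and let $h=-\partial_x^2-2\kappa^2\cosh^{-2}(\kappa x)$, with ground state $\psi=\sqrt{\kappa/2}\,\cosh^{-1}(\kappa x)$. The scattering states of $h$ satisfy $|\psi_k|^2=1-\kappa^2(k^2+\kappa^2)^{-1}\cosh^{-2}(\kappa x)$. Hence, for small $\kappa>0$,
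$$\gamma=f(h)\1(h\geq0)+\Big(\frac1\pi\int_\R\frac{\kappa f(k^2)}{k^2+\kappa^2}\,dk-\frac{4\kappa}\lambda\Big)|\psi\rangle\langle\psi|$$
is a stationary solution of~\eqref{eq:Hartree} with $0\le\gamma\le1$. Its density differs from that of $\gamma_f$ by a small localized bump.
\end{remark}

\subsection{Extensive perturbations of the Fermi gas}

Assume now (A2). We prepare the gas at equilibrium in an external potential and then switch the potential off. This situation was considered for classical particles in~\cite{GLL}, and the relaxation of free quantum gases was studied in~\cite{LaR}.

Let $v_R$ be real potentials on $X_R$, bounded in every $C^m$ uniformly in $R$. Let $\phi$ be any limit point, as $R\to\ii$, of the Gibbs states of $H_R+\sum_iv_R(x_i)$. Such limit points exist by Section~\ref{sec:bounds}. The pair potential used in this preparation may differ from $w$.

To define the evolution, we keep a finite part of the gas. Fix $\chi\in C^\ii_c((-2,2),[0,1])$ with $\chi=1$ on $[-1,1]$, and put $\chi_\ell=\chi(\cdot/\ell)$. If $\gamma^{(n)}$ are the $n$-particle density matrices of $\phi$, let $\phi^\ell$ be the state on the Fock space over $L^2(\R)$ with $n$-particle density matrices $\chi_\ell^{\otimes n}\gamma^{(n)}\chi_\ell^{\otimes n}$.

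\begin{theorem}[Damping of density waves of any amplitude]\label{thm:quench}
Assume (A2). The limit
$$\phi_t(A):=\lim_{\ell\to\ii}\phi^\ell\big(e^{itH}Ae^{-itH}\big)$$
exists for all $t\in\R$ and $A\in\gA$. If $A$ is analytic and $\epsilon>0$, then
\begin{equation}\label{eq:flat}
\big|\phi_t(\sigma_xA)-\phi_t(\sigma_{x'}A)\big|\le C\,(1+|x-x'|)\,|t|^{-\frac17+\epsilon}
\end{equation}
for all $x,x'\in\R$ and $|t|\geq1$. If moreover $\phi$ is periodic, then for every $M$
\begin{equation}\label{eq:periodic}
\sup_{x\in\R}\big|\phi_t(\sigma_xA)-\phi_t(A)\big|\le C_M|t|^{-M}.
\end{equation}
\end{theorem}

The state $\phi$ is periodic when $v_R$ is a fixed periodic potential and $R$ runs through multiples of its period. Then~\eqref{eq:periodic} is a many-body form of nonlinear Landau damping, without any smallness assumption. We do not claim that $\phi_t$ tends to a Gibbs state, which is false in general for $w=0$.

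\subsection*{Notation}
The norms of the Schatten spaces $\gS^1$ and $\gS^2$ are $\|\cdot\|_1$ and $\|\cdot\|_2$. We write $\pscal p=(1+p^2)^{1/2}$, $\dG(h)=\sum_ih_i$, $T=\dG(p^2)$, $w_{ij}=w(\bx_i-\bx_j)$, $W=\sum_{i<j}w_{ij}$ and $\cN_z=\cN_{[z,z+1)}$. A quantity is $O(\ell^{-\ii})$ if it is bounded by $C_M\ell^{-M}$ for every $M$. Constants never depend on $R$.

\section{Local bounds on Gibbs states}\label{sec:bounds}

In this section $H_R$ may include an external potential $\sum_iv(\bx_i)$, on whose $C^m$ norms the constants then depend. For bosons, bounds on local particle numbers go back to Park~\cite{Par}.

\begin{proposition}[Local particle number and momenta]\label{prop:bounds}
There is $\epsilon_0>0$ such that, for every interval $I$ of length one and every multi-index $\alpha$,
\begin{equation}\label{eq:local}
\omega_R\big(e^{\epsilon_0\cN_I}\big)\le C,\qquad \omega_R\big(\dG(p^\alpha\1_I(x)p^\alpha)\big)\le C_\alpha.
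\end{equation}
\end{proposition}

The operator $\dG(1-\Delta)$ on $\cF_I$, with Neumann conditions, has a compact resolvent. Hence~\eqref{eq:local} implies that the restrictions of the $\omega_R$ to any $\gA_I$ are relatively compact in trace norm.

\begin{proof}
\emph{Step 1. Weighted stability.} Fix a center $x_0$ and a length $r_0\geq1$, and set
$$\theta_0(x)=e^{-\pscal{x-x_0}/r_0},\quad \theta=\sum_{n\in\Z}\theta_0(\cdot+nR),\quad \eta=\sqrt\theta,\quad \nu=\sum_i\theta(x_i).$$
We have $|\eta^{(m)}|\le C_m\eta$, $\theta\le C$ and $\int_{X_R}\theta\le C$. With $V_i=\sum_{j\neq i}w_{ij}$, we claim that for a suitable $r_0$
\begin{equation}\label{eq:coercive}
\sum_i\eta(x_i)\big(\tfrac12p_i^2+V_i\big)\eta(x_i)\geq c\,\nu^2-C.
\end{equation}
Extend the configuration periodically to points $\bx_a\in X$, and put $\Sigma=\sum_{z\in\Z}\theta_0(z)\cN_z^2$. Then $\nu^2\le C\Sigma$ and
$$\sum_i\theta(x_i)V_i=\sum_{a,b}\theta_0(x_a)w(\bx_a-\bx_b)-w(0)\nu.$$
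Under (A1), replace $\theta_0(x_a)$ by $\sqrt{\theta_0(x_a)\theta_0(x_b)}$. This changes the double sum by at most $C\Sigma/r_0$, and the new sum is at least $c\Sigma$ by~\eqref{eq:superstable}. Both constants are independent of $r_0$, so~\eqref{eq:coercive} follows for large $r_0$.

Under (A2), the double sum is at least $-C\Sigma$. Filling the Neumann levels of a unit interval gives
\begin{equation}\label{eq:Pauli}
\dG\big(p\1_{[z,z+1)}p\big)\geq c\,(\cN_z-1)_+^3.
\end{equation}
Since $\eta p^2\eta\geq\frac12p\theta p-C\theta$, the cubic terms dominate and we get~\eqref{eq:coercive} again.

Integrating~\eqref{eq:coercive} over $x_0$ yields $H_R\geq\frac34T+c\cN^2/R-C(\cN+R)$. Thus $\Gamma$ is well defined and, at fixed $R$, all exponential moments of $\cN$ are finite.

\smallskip
\emph{Step 2. Particle number.} We use the energy--entropy balance inequality (see~\cite[Thm.~5.3.15]{BR}) in the form
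\begin{equation}\label{eq:EEB}
-\beta\,\omega_R\big(A^*[K,A]\big)-\lambda\,\omega_R(A^*A)\le e^{-\lambda}\omega_R(AA^*),\qquad\lambda\in\R.
\end{equation}
To prove it, expand in an eigenbasis of $K$ and use $s-\lambda\le e^{s-\lambda}$ with $s=\beta(E_n-E_m)$. Below we sum~\eqref{eq:EEB} over families of operators $A$. The left side is then summed first in each eigenvector, which is smooth.

Let $e_k$ be the normalized plane waves on $X_R$ and let $\Theta=e^{\epsilon\nu}$, with $0<\epsilon\le1$. We take $A_k=a(\eta e_k)\Theta$ and $\lambda=\beta|k|^2/2$. Let $\Psi$ be an $N$-particle eigenvector of $K$ and put $G=\eta(x_1)\Theta$. On the $N$-particle space, $K$ is the sum of $p_1^2+V_1+v(\bx_1)-\mu$ and of the operator $K$ for the particles $2,\dots,N$. The IMS formula therefore gives
\begin{multline*}
-\sum_k\Big(\pscal{A_k\Psi,[K,A_k]\Psi}+\tfrac12|k|^2\|A_k\Psi\|^2\Big)\\
=N\pscal{G\Psi,(\tfrac12p_1^2+V_1+v(\bx_1)-\mu)G\Psi}-N\sum_j\|(\nabla_jG)\Psi\|^2.
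\end{multline*}
We have $\sum_j|\nabla_jG|^2\le CG^2(1+\epsilon^2\nu)$. By symmetry and~\eqref{eq:coercive}, the right side is at least $\pscal{\Psi,\Theta^2(c\nu^2/2-C)\Psi}$ when $\epsilon$ is small.

For the right side of~\eqref{eq:EEB} we use $\Theta a^*(f)=a^*(e^{\epsilon\theta}f)\Theta$. With $b=e^{\epsilon\theta}\eta\,e^{\beta\Delta/2}\,\eta e^{\epsilon\theta}$, we find
\begin{equation}\label{eq:AAstar}
\sum_ke^{-\beta|k|^2/2}A_kA_k^*=\Theta\big(\tr b\pm\dG(b)\big)\Theta\le C\Theta^2(1+\nu).
\end{equation}
Hence $\omega_R(\Theta^2\nu^2)\le C\omega_R(\Theta^2)$. Separating the regions $\nu^2\le2C$ and $\nu^2>2C$ shows that $\omega_R(\Theta^2)$ is bounded. Since $x_0$ is arbitrary, this is the first estimate.

\smallskip
\emph{Step 3. Momenta.} Now take $A_k=a(\eta e_k)$ and the same $\lambda$, multiply~\eqref{eq:EEB} by $\beta^{-1}\pscal k^{2m}$ and sum. The right side is bounded, as in~\eqref{eq:AAstar}. With $\Phi=\eta(x_1)\Psi$, the contribution of $\Psi$ to the left side is
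\begin{equation}\label{eq:momenta}
N\,{\rm Re}\,\pscal{\Phi,\pscal{p_1}^{2m}\big(\eta p_1^2\eta^{-1}-\tfrac12p_1^2+V_1+v(\bx_1)-\mu\big)\Phi}.
\end{equation}
The operator $\eta p^2\eta^{-1}-p^2$ has order one, and its coefficients are bounded with all their derivatives.

Fix $\bx_2,\dots,\bx_N$ and cut $X_R$ into cells of length between one and two. On a cell we have $|\partial_{\bx_1}^\alpha V_1|\le C_\alpha n$, where $n-1$ is the number of the other particles within axial distance one of the cell. By interpolation, on this cell,
$$n\|\Phi\|_{H^m}^2\le\delta\|\Phi\|^2_{H^{m+1}}+C_\delta\,n^{m+1}\|\Phi\|_{L^2}^2.$$
So~\eqref{eq:momenta} is at least
$$\frac N4\big\|\pscal{p_1}^{m+1}\Phi\big\|^2-C\sum_{z\in\Z}\theta_0(z)\pscal{\Psi,\cN_{[z-3,z+4]}^{m+2}\Psi}.$$
The Gibbs average of the last sum is bounded by Step 2. We obtain $\omega_R(\dG(\eta\pscal p^{2m+2}\eta))\le C_m$, which implies the second estimate.
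\end{proof}

\section{Relative entropy \& thermodynamic limit}\label{sec:limit}

Here and in the next section $v=0$. We use two facts about the relative entropy. For a unitary operator $U$,
\begin{equation}\label{eq:cost}
\cH(U\Gamma U^*,\Gamma)=\beta\tr\Gamma(U^*KU-K).
\end{equation}
For an observable $0\le Y\le1$ and $\lambda>0$,
\begin{equation}\label{eq:entropy}
\lambda\,\phi(Y)\le\cH(\phi,\omega)+\log\omega(e^{\lambda Y})\le\cH(\phi,\omega)+e^\lambda\omega(Y).
\end{equation}
The following argument adapts Araki's uniqueness proof for chains with bounded surface energy~\cite{Ara75}.

\begin{proof}[Proof of Proposition~\ref{prop:limit}(i)]
Consider two independent gases on $X_R$ and $X_{R'}$, as one Gibbs state on the Fock space over $L^2(X_R)\oplus L^2(X_{R'})$. Let $\vartheta(x)$ be equal to $\pi/2$ on $[-\ell,\ell]$ and vanish outside $[-\ell-1,\ell+1]$, with derivatives bounded independently of $\ell$. Let $U$ be the second quantization of the rotation of the two components by the angle $\vartheta(x)$. It exchanges the two gases in $[-\ell,\ell]$.

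Conjugation by $U$ increases the expected kinetic energy by the expectation of $\dG(|\vartheta'|^2)$, since the cross term changes the particle number of each gas. It modifies the interaction only for pairs within distance two of $\pm\ell$, and it preserves the total number of particles in every interval. By~\eqref{eq:local}, the entropy~\eqref{eq:cost} is therefore at most a constant $C_0$ independent of $\ell$.

Let $\omega$ and $\omega'$ be limit points of $\omega_R$. Both are translation-invariant. For $A=A^*\in\gA_{[-r,r]}$ with $\|A\|\le1/2$, set
$$A_-=\frac1{\ell-r}\int_0^{\ell-r}\sigma_x(A)\,dx,\qquad A_+=\sigma_{\ell+1+r}(A_-).$$
We apply~\eqref{eq:entropy} to the observable $(A_--A_+)^2$ of the first gas. Conjugation by $U$ moves $A_-$ to the second gas and fixes $A_+$. Letting $R,R'\to\ii$, we find
$$\omega'(A_-^2)-2\omega'(A)\omega(A)+\omega(A_+^2)\le\frac{C_0}\lambda+\frac{e^\lambda}\lambda\,\omega\big((A_--A_+)^2\big).$$
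The left side is at least $(\omega(A)-\omega'(A))^2+\|(A_+-\omega(A))\Omega\|^2$. By the mean ergodic theorem, $A_\pm\Omega\to\1(\cP=0)A\Omega$ as $\ell\to\ii$. Letting $\ell\to\ii$ and then $\lambda\to\ii$ gives $\omega(A)=\omega'(A)$ and $\1(\cP=0)A\Omega=\omega(A)\Omega$.
\end{proof}

We will also need to move an observable across $\Gamma^{1/2}$, uniformly in the volume.

\begin{lemma}\label{lem:move}
Let $B\in\gA_I$. Then $\|(\tau^R_t(B)-B)\Gamma^{1/2}\|_2\to0$ as $t\to0$, uniformly for large $R$. For each $\delta>0$ there are operators $B_R$ such that
\begin{equation}\label{eq:move}
\|B\Gamma^{1/2}-\Gamma^{1/2}B_R\|_2\le\delta,\qquad \|B_R\|\le C_{B,\delta}.
\end{equation}
\end{lemma}

\begin{proof}
First let $B$ be the second quantization of a unitary $u$ such that $u-1$ has finite rank, with range in $C^\ii_c(\mathring I\times\T)$. Then $u^*p^2u-p^2$ is bounded and supported in $I\times\T$, and only the pairs meeting $I$ contribute to $B^*WB-W$. Hence $\omega_R(B^*KB-K)\le C$ by~\eqref{eq:local}. The spectral measure $m$ of $[K,\cdot]$ in the vector $B\Gamma^{1/2}\in\gS^2$ thus satisfies $\int E\,dm\le C$ and $\int e^{-\beta E}dm=1$. It follows that $\int|E|\,dm\le C$, and so $\int|e^{itE}-1|^2dm\le C|t|$.

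These $u$ form a strongly dense subgroup of the unitary group of $L^2(I\times\T)$, and the $n$-particle spaces are inequivalent irreducible representations of that group. The corresponding operators $B$ therefore span a strongly dense $*$-subalgebra of $\gA_I$. The first claim now follows from Kaplansky's density theorem and the trace-norm compactness of the restrictions of $\omega_R$.

For~\eqref{eq:move}, let $g$ be a sufficiently narrow normalized Gaussian. Then $\widetilde B=\int g(t)\tau^R_t(B)\,dt$ satisfies $\|(B-\widetilde B)\Gamma^{1/2}\|_2\le\delta$. Moreover $\widetilde B\Gamma^{1/2}=\Gamma^{1/2}B_R$ with $B_R=\int g(t+i\beta/2)\tau^R_t(B)\,dt$.
\end{proof}

\section{Light cone \& dynamics at equilibrium}\label{sec:cone}

Let $P=\dG(\be\cdot p)$. For $|u|\le1$, the operator
$$H^u:=\dG\big((p-u\be)^2\big)+W=H_R-2uP+u^2\cN$$
commutes with $\Gamma$ and generates the evolution $\tau^R_t\sigma_{2ut}$ of observables. We approximate this evolution by a strictly local one.

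Take $0\le\zeta\in C^\ii_c((-1,1))$ such that the functions $\zeta_z=\zeta(\cdot-z)$, $z\in\Z$, add up to one. Let $h^u_z$ be the Friedrichs extension of $(p-u\be)\cdot\zeta_z(x)(p-u\be)$, and put
$$T_z^u=\dG(h_z^u),\qquad W_z=\frac12\sum_{i\neq j}\zeta_z(x_i)w_{ij}.$$
The operator $h_z^u$ vanishes on the functions supported outside the support of $\zeta_z$. So the spectral projections of $T^u_z$ and $W_z$ belong to $\gA_I$ with $I=[z-2,z+2]$. For $m\geq1$ we have
$$(T_z^u)^m\le\cN_I^{m-1}\dG\big((h_z^u)^m\big)\le\cN_I^{2m-1}+\dG\big((h_z^u)^{2m}\big),$$
because all the operators involved commute. Also $|W_z|\le C\cN_I^2$. Hence~\eqref{eq:local} gives
\begin{equation}\label{eq:energy-moments}
\omega_R\big((T_z^u)^m+|W_z|^m\big)\le C_m.
\end{equation}

Fix $0<\kappa<1/2$. For an integer $\ell\geq10$ we set $\lambda=\ell^\kappa$ and
$$H^u_z=T^u_z\1(T^u_z\le\lambda)+W_z\1(|W_z|\le\lambda).$$
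Let $\alpha^{\ell,u}_t$ be the Heisenberg evolution generated by $\sum_{|z|\le\ell}H^u_z\in\gA_{[-\ell-2,\ell+2]}$. Since $H_z^u=\gb_u(H^0_z)$, we have
\begin{equation}\label{eq:covariance}
\alpha_t^{\ell,u}=\gb_u\,\alpha_t^{\ell,0}\,\gb_{-u}.
\end{equation}

\begin{lemma}[Almost linear light cone]\label{lem:cone}
Uniformly for $R\geq12\ell$, $|u|\le1$, $|t|\le\ell^{1-2\kappa}$ and $A\in\gA_{[-\ell/2,\ell/2]}$,
$$\big\|\Gamma^{1/2}\big(\tau_t^R\sigma_{2ut}(A)-\alpha_t^{\ell,u}(A)\big)\Gamma^{1/2}\big\|_1=O(\ell^{-\ii})\|A\|.$$
\end{lemma}

\begin{proof}
Write $A_s=\alpha_s^{\ell,u}(A)$ and differentiate $\Gamma^{1/2}e^{isH^u}A_{t-s}e^{-isH^u}\Gamma^{1/2}$ with respect to $s$. As $H^u$ commutes with $\Gamma$, the norm in the statement is at most
$$|t|\sup_{|s|\le|t|}\Big\|\Gamma^{1/2}\Big[H^u-\sum_{|z|\le\ell}H_z^u\,,\,A_s\Big]\Gamma^{1/2}\Big\|_1.$$
The operator $H^u-\sum_{|z|\le\ell+4}(T_z^u+W_z)$ involves no particle in $[-\ell-2,\ell+2]$, so it commutes with $A_s$. By~\eqref{eq:energy-moments}, $\|(T^u_z+W_z-H_z^u)\Gamma^{1/2}\|_2\le C_m\lambda^{-m}$ for every $m$, so these differences contribute $O(\ell^{-\ii})\|A\|$.

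The remaining terms are the $[H^u_z,A_s]$ with $\ell<|z|\le\ell+4$. For a sum of terms of norm at most $2\lambda$, supported in the intervals $[z-2,z+2]$, the Lieb--Robinson bound~\cite{LiR,NSY} states that
$$\|[B,A_s]\|\le C\|A\|\|B\|e^{C\lambda|s|-r}$$
whenever $B$ is supported in one of these intervals, at distance $r$ from the support of $A$. Its proof only uses that observables with disjoint supports commute. Here $r\geq\ell/2-2$ and $\lambda|s|\le\ell^{1-\kappa}$, which gives the result.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:limit}(ii)]
Fix $t$ and $A$, write $\alpha^\ell_t=\alpha_t^{\ell,0}$, and let $Y=\tau_t^R(A)-\alpha_t^\ell(A)$. Then
$$\|Y\Gamma^{1/2}\|_2^2=\omega_R\big(\alpha^\ell_t(A^*A)-\tau^R_t(A^*A)\big)+2{\rm Re}\,\pscal{\tau^R_t(A)\Gamma^{1/2},Y\Gamma^{1/2}}_{\gS^2}.$$
By~\eqref{eq:move}, $\tau^R_t(A)\Gamma^{1/2}$ is within $\delta$ of $\Gamma^{1/2}\tau_t^R(A_R)$. Lemma~\ref{lem:cone} thus bounds the right side by $4\delta\|A\|+C_{A,\delta}\,\ell^{-1}$ for large $\ell$. Hence
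\begin{equation}\label{eq:strong}
\lim_{\ell\to\ii}\ \sup_{R\geq12\ell}\big\|\big(\tau^R_t(A)-\alpha^\ell_t(A)\big)\Gamma^{1/2}\big\|_2=0,
\end{equation}
and $\alpha_t^\ell(A)\Omega$ is a Cauchy sequence.

Next,~\eqref{eq:move} implies, for every bounded $Z$,
\begin{equation}\label{eq:separating}
\|ZB\Gamma^{1/2}\|_2\le C_{B,\delta}\|Z\Gamma^{1/2}\|_2+\delta\|Z\|.
\end{equation}
In the limit we get $\|ZB\Omega\|\le C_{B,\delta}\|Z\Omega\|+\delta\|Z\|$ for $Z\in\gA$, and then for $Z\in\gM$ by Kaplansky's theorem. Therefore $\Omega$ is separating, and $\alpha^\ell_t(A)$ converges strongly to some $\tau_t(A)\in\gM$. The map $\tau_t$ is multiplicative, and~\eqref{eq:Green} follows from~\eqref{eq:strong} and~\eqref{eq:separating}.

By~\eqref{eq:strong} again,
$$\pscal{\tau_s(B)\Omega,\tau_t(A)\Omega}=\lim_{R\to\ii}\omega_R\big(B^*\tau^R_{t-s}(A)\big).$$
So $U_tA\Omega:=\tau_t(A)\Omega$ defines isometries with $U_s^*U_t=U_{t-s}$, that is, a unitary group. It fixes $\Omega$, it commutes with the translations, and it is strongly continuous by Lemma~\ref{lem:move}. We write $U_t=e^{it\cL}$. Multiplicativity gives $U_tA=\tau_t(A)U_t$, which completes the proof.
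\end{proof}

The symmetrized correlations converge as well:
\begin{equation}\label{eq:symmetrized}
\cC_R(x,t):=\tr\big(\Gamma^{1/2}B^*\Gamma^{1/2}\tau^R_t\sigma_x(A)\big)\ \longrightarrow\ \pscal{B\Omega,e^{-\beta\cL/2}e^{it\cL-ix\cP}A\Omega}.
\end{equation}
Indeed, by polarization we may take $B=A$. Write $\omega_R(A^*\tau^R_t\sigma_x(A))=\int e^{i(tE-xk)}dm_R(E,k)$. By~\eqref{eq:Green} and L\'evy's continuity theorem, $m_R$ converges weakly to the joint spectral measure of $(\cL,\cP)$ in the vector $A\Omega$. In an eigenbasis of $K$ and $P$ we see that $\cC_R(x,t)=\int e^{-\beta E/2}e^{i(tE-xk)}dm_R$ and $\int e^{-\beta E}dm_R=\omega_R(AA^*)\le\|A\|^2$. The last bound gives uniform integrability. It also shows that $A\Omega$ is in the domain of $e^{-\beta\cL/2}$.

\section{Galilean boosts \& return to equilibrium}\label{sec:boost}

The next estimate expresses that the mean velocity of the gas in an interval of length $\ell$ is spread smoothly over the scale $\ell^{-1/2}$. An external potential is allowed, as in Section~\ref{sec:bounds}.

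\begin{proposition}[Regularity with respect to boosts]\label{prop:boost}
Let $\ell\geq10$ be an integer and let $R\geq12\ell$. Let $Y(u)$ and $Z(u)$ be holomorphic on the strip $|{\rm Im}\,u|<1$, with values in the unit ball of $\gA_{[-2\ell,2\ell]}$. Then the function
$$F(u)=\tr\Big(\Gamma^{1/2}\,\gb_u\big(Y(u)\big)\,\Gamma^{1/2}\,\gb_u\big(Z(u)\big)\Big),\qquad u\in\R,$$
satisfies $|F^{(n)}(u)|\le C_n\,\ell^{n/2}$ for all $n\geq0$.
\end{proposition}

\begin{proof}
Take $f\in C^\ii_c((-5\ell,5\ell))$ with $f(x)=x$ on $[-2\ell,2\ell]$ and $|f'|\le1$. The operator $D=\sum_if(x_i)$ is bounded on each $N$-particle space. We set $\Xi(u)=e^{-iuD}\Gamma^{1/2}e^{iuD}$, so that
$$F(u)=\tr\big(\Xi(u)Y(u)\Xi(u)Z(u)\big).$$
On each $N$-particle space $\Xi$ is entire. By Cauchy's estimates, it suffices to prove that $\|\Xi(u)\|_2\le C$ for $|{\rm Im}\,u|\le c\ell^{-1/2}$. This norm does not depend on ${\rm Re}\,u$, so we take $u=is$.

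We have $e^{sD}Ke^{-sD}=K'+isJ$, with the self-adjoint operators
$$K'=K-s^2\dG(|f'|^2),\qquad J=\dG\big(f'\,\be\cdot p+\be\cdot p\,f'\big).$$
On each $N$-particle space, Trotter's formula expresses $e^{-\beta(K'+isJ)/2}$ as the strong limit of $(e^{-\beta K'/(2n)}e^{-i\beta sJ/(2n)})^n$. The second factor is unitary. H\"older's inequality in Schatten spaces and Fatou's lemma therefore give
$$\|e^{-\beta(K'+isJ)/2}\|_2^2\le\tr e^{-\beta K'}.$$
By the Golden--Thompson inequality~\cite{Sim} and the convexity of the exponential,
$$\|\Xi(is)\|_2^2\le\omega_R\big(e^{\beta s^2\cN_{[-5\ell,5\ell]}}\big)\le\sup_z\,\omega_R\big(e^{10\beta\ell s^2\cN_z}\big).$$
This is bounded for $10\beta\ell s^2\le\epsilon_0$, by~\eqref{eq:local}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
We may assume that $|t|$ is large. Let $\ell=\lceil|t|^{1+\epsilon}\rceil$, and choose $\kappa$ in Section~\ref{sec:cone} such that $(1+\epsilon)(1-2\kappa)\geq1$. Lemma~\ref{lem:cone} gives, for $|u|\le1$ and $R\geq12\ell$,
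$$\cC_R(2ut,t)=F(u)+O(|t|^{-\ii}),\qquad F(u):=\tr\big(\Gamma^{1/2}B^*\Gamma^{1/2}\alpha_t^{\ell,u}(A)\big).$$
By~\eqref{eq:covariance}, $F$ has the form of Proposition~\ref{prop:boost} with
$$Y(u)=\gb_{-u}(B^*),\qquad Z(u)=\alpha_t^{\ell,0}\big(\gb_{-u}(A)\big).$$
Since $A$ and $B$ are analytic, these functions are holomorphic and bounded on the strip, uniformly in $t$. Thus, for $|x|\le2|t|$,
\begin{equation}\label{eq:smooth}
\cC_R(x,t)=\widetilde F(x)+O(|t|^{-\ii}),\qquad |\widetilde F^{(n)}(x)|\le C_n|t|^{-n(1-\epsilon)/2},
\end{equation}
where $\widetilde F(x)=F(x/(2t))$.

Write $g(\xi)=\int\psi(x)e^{-ix\xi}dx$. As $g$ vanishes near zero, for every $n$ we have $\psi=\psi_n^{(n)}$ with $\psi_n$ in the Schwartz class. By~\eqref{eq:symmetrized} and the bound $|\cC_R|\le\|A\|\|B\|$, the scalar product in~\eqref{eq:decay} is the limit of $\int k\psi(kx)\,\cC_R(x,t)\,dx$. Since $k|t|\geq|t|^{1/2}$, we may insert the cutoff $\chi(x/t)$ at the price of $O(|t|^{-\ii})$, and then replace $\cC_R$ by $\widetilde F$. Integrating by parts $n$ times and using~\eqref{eq:smooth}, we obtain
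$$\Big|\int k\psi(kx)\chi(x/t)\widetilde F(x)\,dx\Big|\le C_n\big(k|t|^{(1-\epsilon)/2}\big)^{-n}\le C_n|t|^{-n\epsilon/2}.$$
As $n$ is arbitrary, this proves~\eqref{eq:decay}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:return}]
Let $A$ be analytic, let $g\in C^\ii_c(\R\setminus\{0\})$, and let $m$ be the spectral measure of $\cL$ in the vector $g(\cP)A\Omega$. By Theorem~\ref{thm:decay}, applied to $|g|^2$ with $k=1$, the finite measure $e^{-\beta E/2}dm(E)$ has an integrable Fourier transform. So $m$ is absolutely continuous.

For $A\in\gA_I$ we have $A\1(\cN_I\le n)\Omega\to A\Omega$. Hence the above vectors span a dense subspace of $(\ker\cP)^\perp$, which equals $\{\Omega\}^\perp$ by Proposition~\ref{prop:limit}. This proves the statement on the spectrum.

By the Riemann--Lebesgue lemma, $e^{it\cL}$ converges weakly to $|\Omega\rangle\langle\Omega|$. For $A\in\gM$ and $Y\in\gM'$, we deduce that
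$$\tau_t(A)Y\Omega=Ye^{it\cL}A\Omega\rightharpoonup\omega(A)Y\Omega.$$
The vectors $Y\Omega$ are dense because $\Omega$ is separating. So the bounded family $\tau_t(A)$ converges weakly to $\omega(A)$, and therefore it converges against every density matrix.

Finally, let $\cH(\phi,\omega)<\ii$. By~\eqref{eq:entropy}, for $A\in\gA$,
$$|\phi(A)|^2\le\phi(A^*A)\le\lambda^{-1}\cH(\phi,\omega)\|A\|^2+\lambda^{-1}e^\lambda\|A\Omega\|^2.$$
By the Hahn--Banach theorem, $\phi$ is the sum of a functional $\pscal{\xi,\,\cdot\,\Omega}$ with $\xi\in\gH$ and of a functional of norm at most $(\cH(\phi,\omega)/\lambda)^{1/2}$. It is thus a norm limit of normal functionals, and so it is normal.
\end{proof}

\section{Light cone \& damping far from equilibrium}\label{sec:quench}

We now consider fermions on $\R$, and $\tau_t$ denotes the evolution generated by $H=T+W$ on Fock space. Stationarity is lost, so the bounds on the momenta have to be propagated. For a gas of length $\ell$, energy conservation alone allows momenta of size $\ell^{1/2}$. This would give the cone $\ell\sim t^2$, which is just too wide. We gain a power from the fact that two-body collisions on the line preserve all symmetric functions of the momenta.

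We consider density matrices $G$ on Fock space which commute with $\cN$ and satisfy
\begin{equation}\label{eq:admissible}
\tr(\cN^kG)\le c_k\ell^k,\qquad \tr\big(\dG(\pscal p^{2k})G\big)\le c_k\ell,\qquad k\geq0.
\end{equation}
The constants below depend on $w$, on the sequence $(c_k)$ and on a fixed $0<\epsilon<1/2$.

\begin{proposition}[Subquadratic light cone]\label{prop:cone}
Let $G$ and $G'$ satisfy~\eqref{eq:admissible} and define the same state on $\gA_{[-\ell,\ell]}$. Then, uniformly for $|t|\le\ell^{7/12-\epsilon}$ and $A\in\gA_{[-\ell/2,\ell/2]}$,
$$\tr\big((G-G')\tau_t(A)\big)=O(\ell^{-\ii})\|A\|.$$
\end{proposition}

We first show how this implies the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:quench}]
We recall the construction of $\phi^\ell$ from~\cite{Lew}. Let $\mathcal U$ be the second quantization of the isometry $f\mapsto\chi_\ell f\oplus(1-\chi_\ell^2)^{1/2}f$, and put $\cE_\ell(Y)=\mathcal U^*(Y\otimes1)\mathcal U$. This is a normal, positive, unital map from the number-conserving operators on Fock space to $\gA_{[-2\ell,2\ell]}$. It commutes with the boosts, it is the identity on $\gA_{[-\ell,\ell]}$, and $\phi^\ell=\phi\circ\cE_\ell$.

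By Proposition~\ref{prop:bounds} and lower semi-continuity, $\phi^{\ell'}$ satisfies~\eqref{eq:admissible} for $\ell\le\ell'\le2\ell$. Applying Proposition~\ref{prop:cone} on dyadic scales shows that $\phi_t$ exists and that
\begin{equation}\label{eq:approx}
\phi_t(A)=\phi^\ell(\tau_tA)+O(\ell^{-\ii})\|A\|
\end{equation}
for $t$ and $A$ as in that proposition. The same proposition shows that the limit does not change if the cutoff is centered at another point. The construction therefore commutes with translations, and all estimates are uniform over the translates of $\phi$.

Let $A$ be analytic, let $0<\epsilon<1/7$, and take $\ell=\lceil|t|^{12/7+2\epsilon}\rceil$ with $|t|$ large. On Fock space, conjugation by $e^{iu\sum x_i}$ turns $H$ into $H-2uP+u^2\cN$, so~\eqref{eq:Galilei} holds exactly. The function $F(x)=\phi^\ell(\tau_t\sigma_xA)$ thus satisfies
$$F(2ut)=\phi\big(\gb_u(Z(u))\big),\qquad Z(u)=\cE_\ell\,\tau_t\big(\gb_{-u}(A)\big).$$
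We apply Proposition~\ref{prop:boost} with $Y=1$ to the Gibbs states which converge to $\phi$. The bounds on the derivatives pass to the limit and give
$$|F^{(n)}(x)|\le C_n\big(\ell^{1/2}/|t|\big)^n\le C_n'|t|^{-n(1/7-\epsilon)}.$$
By~\eqref{eq:approx}, used with a smaller $\epsilon$, we have $\phi_t(\sigma_xA)=F(x)+O(|t|^{-\ii})$ for $|x|\le\ell/4$. The case $n=1$ yields~\eqref{eq:flat} for $x'=0$ and $|x|\le1$. The general case follows by translation and the triangle inequality.

If $\phi$ has period $b$, then so does $\phi_t$. Hence $F(jb)=\phi_t(A)+O(|t|^{-\ii})$ for $j=0,\dots,n-1$. Polynomial interpolation at these points gives $F(x)=\phi_t(A)+O(|t|^{-n(1/7-\epsilon)})$ on $[0,b]$, which proves~\eqref{eq:periodic}.
\end{proof}

We turn to the momentum bounds needed for Proposition~\ref{prop:cone}. Put $\Lambda=T+\cN$ and $n_*=\max_z\cN_z$. If $\Phi$ is antisymmetric in all but at most $k$ of its variables, then~\eqref{eq:Pauli}, applied to the other variables, gives
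\begin{equation}\label{eq:cubic}
\pscal{\Phi,n_*^3\Phi}\le\sum_z\pscal{\Phi,\cN_z^3\Phi}\le C_k\pscal{\Phi,\Lambda\Phi}.
\end{equation}

\begin{lemma}[Powers of the energy]\label{lem:energy}
Under~\eqref{eq:admissible} we have $\|\Lambda^ke^{-itH}G^{1/2}\|_2\le C_k\ell^k$ for all $t\in\R$ and all integers $k\geq0$.
\end{lemma}

\begin{proof}
We work with $N\geq1$ particles, and $\nabla^r$ denotes the tensor of all derivatives of order $r$ on $\R^N$, with its Euclidean norm. We have $W^2\le C(\sum_z\cN_z^2)^2\le CN\sum_z\cN_z^3$. For $r\geq1$ we have $|\nabla^rW|^2\le C_r\sum_z\cN_z^3$, since each non-zero entry involves one particle or two neighboring particles. The Leibniz rule and~\eqref{eq:cubic}, applied to the derivatives of an antisymmetric $\Psi$, give for $k\geq1$
$$\|\Lambda^{k-1}W\Psi\|\le C_kN^{1/2}\|\Lambda^{k-1/2}\Psi\|\le\tfrac12\|\Lambda^k\Psi\|+C_k'N^k\|\Psi\|.$$
Since $\Lambda=H+N-W$, it follows by induction that $\|\Lambda^k\Psi\|$ is equivalent to $\sum_{j\le k}N^{k-j}\|H^j\Psi\|$, uniformly in $N$. This quantity is conserved, so it is enough to take $t=0$. There the claim follows from~\eqref{eq:admissible} and from
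$$\Lambda^m\le\cN^{m-1}\dG(\pscal p^{2m})\le\ell^{1-m}\cN^{2m-1}+\ell^{m-1}\dG(\pscal p^{4m}).\qedhere$$
\end{proof}

We regard $\Psi(t)=e^{-itH}G^{1/2}$ as a wave function with values in an auxiliary Hilbert space, and we set $M_k(t)^2=\sum_i\|\pscal{p_i}^k\Psi(t)\|^2$. Lemma~\ref{lem:energy} justifies the computations below.

\begin{lemma}[Growth of the momenta]\label{lem:momenta}
Under~\eqref{eq:admissible} we have $M_k(t)\le C_k\,\ell^{1/2+5k/12}$ for $|t|\le\ell^{7/12-\epsilon}$ and all integers $k\geq2$.
\end{lemma}

\begin{proof}
\emph{Step 1. A modified moment.} Let $E=p_1^2+p_2^2$. The symmetric polynomial $S=\pscal{p_1}^{2k}+\pscal{p_2}^{2k}$ can be written as $\sum_{r=0}^kq_r(p_1+p_2)E^r$ with $\deg q_r\le2k-2r$. Define
$$B_{12}=\sum_{r=1}^kq_r(p_1+p_2)\sum_{s=0}^{r-1}E^s\,w_{12}\,E^{r-1-s}.$$
Since $p_1+p_2$ commutes with $w_{12}$, we have $[E,B_{12}]=[S,w_{12}]$. Therefore
\begin{equation}\label{eq:modified}
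\Big[H\,,\,\sum_i\pscal{p_i}^{2k}+\sum_{i<j}B_{ij}\Big]=\sum_{i<j}[W,B_{ij}].
\end{equation}
Both $B_{ij}$ and $[W,B_{ij}]$ are differential operators in $(x_i,x_j)$ with coefficients supported in $|x_i-x_j|\le1$. Their orders are at most $2k-2$ and $2k-3$. Their coefficients, together with the derivatives in $(x_i,x_j)$, are bounded by $C$ and by $Cn_*$ respectively.

\smallskip
\emph{Step 2. Estimates on pairs.} Put $L=\ell^{1+\epsilon}$. We claim that, for $s\in\{0,1\}$ and $a+b\le r$,
\begin{multline}\label{eq:pairs}
\sum_{i\neq j}\big\|n_*^{s/2}\1(|x_i-x_j|\le1)\,p_i^ap_j^b\Psi\big\|^2\\
\le C\sum_i\sum_{c\le r}\big\|n_*^{(s+1)/2}p_i^c\Psi\big\|^2\le CL^{(s+1)/3}(M_r^2+1).
\end{multline}
To prove the first inequality, cover the strip $|x_i-x_j|\le1$ by the squares $[z,z+1)\times[z',z'+1)$ with $|z-z'|\le1$. For fixed values of the other variables, $n_*$ is constant on each square. On a square, the mixed derivatives of order at most $r$ are controlled in $L^2$ by the pure ones, as one sees by extending in each variable separately and taking the Fourier transform. For a given $i$, at most $3n_*$ indices $j$ contribute.

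For the second inequality we use $n_*^{s+1}\le L^{(s+1)/3}(1+n_*^3/L)$ and apply~\eqref{eq:cubic} to $p_i^c\Psi$. Then we write $\Lambda\le L+\Lambda\1(\Lambda>L)$. The last term contributes at most $C\pscal{\Psi,\Lambda^{r+2}\1(\Lambda>L)\Psi}$, which is $O(\ell^{-\ii})$ by Lemma~\ref{lem:energy}.

\smallskip
\emph{Step 3. Conclusion.} Let $t_*=\ell^{7/12-\epsilon}$, and let $p_*\geq1$ be the smallest number such that $M_k(t)^2\le\ell p_*^{2k}$ for $|t|\le t_*$. Since $M_0^2\le c_0\ell$, H\"older's inequality gives $M_r^2\le C\ell p_*^{2r}$ for $r\le k$. We integrate by parts to put $k-1$ derivatives on the left, and we use~\eqref{eq:pairs}:
\begin{align*}
\sum_{i<j}|\pscal{\Psi,B_{ij}\Psi}|&\le CL^{1/3}\ell\,p_*^{2k-2},\\
\sum_{i<j}|\pscal{\Psi,[W,B_{ij}]\Psi}|&\le CL^{2/3}\ell\,p_*^{2k-3}.
\end{align*}
Integrating~\eqref{eq:modified} in time, we obtain
$$p_*^{2k}\le C+CL^{1/3}p_*^{2k-2}+Ct_*L^{2/3}p_*^{2k-3}.$$
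Hence $p_*\le C(L^{1/6}+t_*^{1/3}L^{2/9})\le C\ell^{5/12}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cone}]
We cut off the momenta at $Q=\ell^{5/12+\epsilon/2}$ and show that the resulting dynamics propagates at speed $CQ$.

\smallskip
\emph{Step 1. Removal of high momenta.} Fix a large integer $m$. Take a real even $\varrho\in C^\ii_c((-1,1))$ with $\int\varrho(x)e^{-ix\xi}dx=1+O(|\xi|^m)$. Let $J$ be the convolution by $\varrho_Q=Q\varrho(Q\,\cdot)$, and let $b_x=a(\varrho_Q(\cdot-x))$. Then $\|b_x\|^2\le CQ$ and $\|\partial_xb_x\|^2\le CQ^3$. Define
$$\widetilde H=\int(\partial_xb_x)^*\partial_xb_x\,dx+\frac12\iint w(x-y)\,b_x^*b_y^*b_yb_x\,dx\,dy.$$
Equivalently, $\widetilde H=\sum_iJ_i^2p_i^2+\sum_{i<j}J_iJ_jw_{ij}J_iJ_j$. The multiplier $J$ is bounded and satisfies $|1-J|\le C|p/Q|^m$, and $w$ is smooth. Hence, by Lemma~\ref{lem:momenta},
\begin{align*}
\|(H-\widetilde H)\Psi(t)\|&\le CQ^{-m}\|\cN^2\pscal{p_1}^{m+2}\Psi(t)\|\\
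&\le CQ^{-m}\|\cN^4\Psi\|^{1/2}M_{2m+4}(t)^{1/2}\le C\ell^{4-m\epsilon/2}.
\end{align*}
By Duhamel's formula, replacing $H$ by $\widetilde H$ in $\tr(G\tau_t(A))$ costs at most $C\ell^{5-m\epsilon/2}\|A\|$. The same holds for $G'$.

\smallskip
\emph{Step 2. Propagation for the smeared fields.} Restrict all the integrals in $\widetilde H$ to $I=[-\ell+1,\ell-1]$. This gives an operator $\dG(h)+\widetilde W\in\gA_{[-\ell,\ell]}$, with $h=Jp\1_IpJ$. We call $\alpha_t$ the evolution that it generates. With $\1_z=\1_{[z,z+1)}$, set
$$|f|_*=\sum_{z\in\Z}e^{-|z|}\|\1_zf\|,\qquad F(t)=\sup_{|s|\le t}\ \sup_{|f|_*\le1}\big\|[A,\alpha_s(a^\#(f))]\big\|,$$
where $a^\#$ stands for $a$ or $a^*$. The commutator vanishes if $f$ is supported outside $[-\ell,\ell]$, so $F$ is finite. In the same way $F(0)\le Ce^{\ell/2}\|A\|$.

The kernel of $h$ vanishes for $|x-y|>2/Q$, and its integral in absolute value over either variable is at most $CQ^2$. Schur's test gives $\|e^{\pm2x}he^{\mp2x}-h\|\le CQ$. For $|s|\le1/Q$ we deduce that $\|\1_ze^{ish}\1_{z'}\|\le Ce^{-2|z-z'|}$, and therefore $|e^{ish}f|_*\le C|f|_*$.

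For the interaction, the anticommutation relations give
$$[a(f),\widetilde W]=\int_Ib_y^*b_y\,a(f_y)\,dy,\qquad f_y=J\1_Iw(\cdot-y)Jf.$$
The function $f_y$ is supported in $[y-2,y+2]$, and $\int e^{-|y|}\|f_y\|\,dy\le C|f|_*$. The Leibniz rule for commutators thus yields
$$\big\|\big[A,\alpha_s([\widetilde W,a^\#(f)])\big]\big\|\le CQ\,F(|s|)\,|f|_*.$$
We insert these two bounds in Duhamel's formula
$$\alpha_{t+s}(a^\#(f))=\alpha_t\big(a^\#(e^{ish}f)\big)+i\int_0^s\alpha_{t+s'}\big([\widetilde W,a^\#(e^{i(s-s')h}f)]\big)\,ds'.$$
The result is $F(t+s)\le CF(t)+CQs\,F(t+s)$ for $t\geq0$ and $0\le s\le1/Q$. Iterating with steps $s=c/Q$, we obtain $F(t)\le Ce^{CQt}F(0)$.

\smallskip
\emph{Step 3. Conclusion.} The terms of $\widetilde H$ omitted in Step 2 only contain fields at points $|x|\geq\ell-2$. Since $Q|t|\le\ell^{1-\epsilon/2}$, Duhamel's formula gives
$$\big\|e^{it\widetilde H}Ae^{-it\widetilde H}-\alpha_t(A)\big\|\le C|t|\,Q^3e^{-\ell}F(|t|)=O(\ell^{-\ii})\|A\|.$$
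Finally $\alpha_t(A)$ belongs to $\gA_{[-\ell,\ell]}$, on which $G$ and $G'$ agree. As $m$ was arbitrary, the proposition follows.
\end{proof}

\end{document}
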